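\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Rem}{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1: }}{\hfill$\square$\par\medskip}
\newcommand\h{h_{\mathrm{top}}}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\A{\mathcal A}
\newcommand\ph{\varphi}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Flat}{Flat}

\begin{document}

\title{Smooth metrics integrable by Killing tensors\\ have $\h(g)=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Definitions and results}\label{S1}

\begin{dfn}
Let $U$ be an open subset of a symplectic manifold $(W^{2n},\omega)$. Functions $F_1,\dots,F_k$ have {\bf defect at most $d$} on $U$ if their differentials are linearly independent on $U$ and the restriction of $\omega$ to their common level sets in $U$ has rank at most $2d$. If $d=0$, they form a {\bf complete family} on $U$.
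\end{dfn}

\begin{dfn}
A $C^\infty$ function $P$ on $T^*M\setminus 0$ is {\bf analytic in momenta} if, in canonical coordinates $(x,p)$, each derivative $\partial_x^\alpha P$ is real-analytic in $p$ for every fixed $x$. A quotient $P/Q$ of two such functions is {\bf meromorphic in momenta} if $Q$ vanishes identically on no fiber. It is an {\bf integral} of a geodesic flow if it Poisson commutes with the Hamiltonian on the set $Q\ne0$.
\end{dfn}

Independent commuting functions $F_1,\dots,F_k$ have defect $n-k$. A complete family of $n$ integrals means Liouville integrability, and complete families with $k>n$ occur in noncommutative integrability \cite{N,MF}. The basic examples of integrals meromorphic in momenta are the polynomial ones, i.e.\ Killing tensors, and the rational ones. Their dependence on $x$ is only required to be smooth. Throughout, smooth means $C^\infty$, and $n=\dim M\ge2$.

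Integrability by smooth integrals does not force the topological entropy $\h(g)$ of a geodesic flow to vanish, as Bolsinov and Taimanov discovered \cite{BT}. Paternain proved that it does if the singularities are non-degenerate \cite{P2}. Kruglikov and Matveev \cite{KM1} proved $\h(g)=0$ for every smooth metric $g$ on a closed connected manifold that has a geodesically equivalent metric, strictly non-proportional to $g$ at one point. Such a metric has $n$ commuting quadratic integrals of a special form, and the proof rests on a description of their singularities. They singled out two general cases as open, those of real-analytic integrals and of integrals polynomial in momenta.

The first case was recently settled by Chen and Jiang \cite{CJ} and by Liu, Liu and Zhang \cite{LLZ}: a real-analytic metric with $n$ independent commuting real-analytic integrals has zero entropy. This does not contain the theorem of \cite{KM1}, since the metrics there depend on arbitrary smooth functions. Our main result settles the second case.

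\begin{theorem}\label{th1}
Let $g$ be a smooth Riemannian metric on a closed connected manifold $M^n$. Assume that its geodesic flow has integrals $F_1,\dots,F_k$ which are polynomial, or more generally meromorphic, in momenta, and which form a complete family on some non-empty open subset of $T^*M$. Then $\h(g)=0$.
\end{theorem}

Nothing is assumed about the degrees or the singularities of the integrals. They may have poles and need not commute.

Zero entropy restricts the topology of $M$. By the theorems of Dinaburg \cite{D} and Paternain \cite{P1} we obtain:

\begin{Cor}\label{cor1}
Under the assumptions of Theorem~\ref{th1}, the group $\pi_1(M)$ has subexponential growth. If it is finite, then $M$ is rationally elliptic, i.e.\ $\sum_{j\ge2}\dim\pi_j(M)\otimes\Q<\infty$.
\end{Cor}

So no smooth metric on a closed hyperbolic manifold, on a closed Sol-manifold or on a K3 surface is integrable by Killing tensors. For surfaces of genus at least two this is Kolokoltsov's theorem \cite{Ko}. The higher-dimensional obstructions in \cite{T,P2,CJ,LLZ} require analyticity or conditions on the singular set.

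The next theorem explains why analyticity is not needed: it locates the entropy of an arbitrary smooth integrable system. For a differential form $\Theta$, let $\Flat(\Theta)$ be the closed set of points where $\Theta$ is {\bf flat}, i.e.\ where its coefficients vanish with all their derivatives.

\begin{theorem}\label{th2}
Let $K$ be a compact subset of a symplectic manifold $(W,\omega)$, and let $\ph$ be a smooth symplectomorphism between two neighborhoods of $K$ with $\ph(K)=K$. Let $F_1,\dots,F_k$ be smooth $\ph$-invariant functions such that $\Omega=dF_1\wedge\dots\wedge dF_k$ satisfies $\Omega\wedge\omega=0$. Then
$$
\h(\ph|_K)=\h(\ph|_{K\cap\Flat(\Omega)}),
$$
where the entropy of the empty set is zero.
\end{theorem}

The equation $\Omega\wedge\omega=0$ says that the family is complete wherever it is independent. Thus singularities of finite order carry no entropy, however degenerate they are. If $W$ is connected and $\Omega\not\equiv0$ is real-analytic, then $\Flat(\Omega)$ is empty, and we recover the vanishing theorems of \cite{CJ,LLZ}. The same holds in quasi-analytic classes. In the analytic case \cite{CJ} also gives a polynomial bound for the number of geodesics joining two generic points; we do not extend that bound.

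The integrals need not even be defined on $T^*M$. We say that a function $F$ on the cotangent bundle of the universal cover $\widetilde M$, polynomial in momenta, has {\bf subexponential growth} if for every $\eps>0$
$$
\|F\|_x:=\max_{|p|\le1}|F(x,p)|\le C_\eps\, e^{\eps\,\mathrm{dist}(x,x_0)}\qquad(x\in\widetilde M).
$$

\begin{theorem}\label{th3}
Let $g$ be a smooth Riemannian metric on a closed connected manifold $M$. Assume that the geodesic flow of $\widetilde M$ has polynomial integrals of subexponential growth which form a complete family on some non-empty open set. Then $\h(g)=0$.
\end{theorem}

The growth condition cannot be omitted, and the theorem applies to analytic metrics that are not analytically Liouville integrable on $M$; see Section~\ref{S6}. Theorems~\ref{th1} and~\ref{th3} are the case $d=0$ of an inequality that holds for any number of integrals.

\begin{theorem}\label{th4}
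In Theorem~\ref{th1} or Theorem~\ref{th3}, replace completeness by the assumption that the integrals have defect at most $d$ on some non-empty open set. Let $\mu$ be an ergodic probability measure for the time-one map $\ph$ of the geodesic flow on the unit cotangent bundle of $M$. Let $\chi_1\ge\dots\ge\chi_s$ be its positive Lyapunov exponents, repeated according to multiplicity. Then there is a $\Q$-linear subspace $V\subset\R$ with $\dim_\Q V\le d$ such that
\begin{equation}\label{ineq}
h_\mu(\ph)\le\sum_{i:\ \chi_i\in V}\chi_i .
\end{equation}
\end{theorem}

Ruelle's inequality \cite{R} has all the $\chi_i$ on the right. If they are rationally independent, at most $d$ of them remain in (\ref{ineq}). In the setting of \cite{KM1} we get a statement with no assumption of strict non-proportionality.

\begin{Cor}\label{cor2}
Let $g$ and $\bar g$ be Riemannian metrics on a closed connected $M^n$ with the same unparameterized geodesics. If $\det(g-t\bar g)$ has $k$ distinct roots at some point, then (\ref{ineq}) holds with $d=n-k$. For $k=n$ this gives $\h(g)=0$.
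\end{Cor}

We now describe the proof and its sources. The passage from integrals to their lowest-order terms is due to Ziglin \cite{Z}. Its use for entropy appears in \cite{LLZ}, which is the closest work to ours. There an ergodic measure is placed on an invariant analytic submanifold of least dimension. The leading terms of the integrals along this submanifold are shown to have zero Lyapunov weight, and this forces the tangent exponents to vanish. We use the same interplay between leading terms and exponents. However, the analytic stratification theory and the identity theorem, on which \cite{LLZ} relies, are unavailable for smooth functions. Steps 1 and 4 below take their place.

\begin{enumerate}
\item Using minors of jet matrices of the integrals, we construct countably many smooth submanifolds. Differentiation along them takes lowest-order terms of integrals to lowest-order terms of integrals. The construction involves neither the flow nor the measure, so it also works on a noncompact cover.
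\item The exponents that occur in their tangent spaces span a space of dimension at most $d$ over $\Q$.
\item Only these exponents contribute to the entropy, although the submanifolds need not be invariant.
\item For integrals meromorphic in momenta, flatness spreads along fibers and along geodesics. Hence it does not occur at all.
\end{enumerate}

\section{Algebra behind integrability}\label{S2}

\subsection{Initial forms and Ziglin's Lemma}

Let $G$ be a smooth function on a manifold $W$ which is not flat at $z$. The first non-zero homogeneous term of its Taylor series is a well-defined polynomial $[G]_z$ on $T_zW$, called the {\bf initial form}. Its degree is denoted by $\ord_zG$; flat functions have order $\infty$. Initial forms are multiplicative, and $[G\circ\ph]_z=[G]_{\ph(z)}\circ d_z\ph$ for a diffeomorphism $\ph$.

To treat functions and quotients together, consider smooth functions $P_0,\dots,P_k$, $k\ge1$, on a symplectic manifold, and put
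\begin{equation}\label{Omega}
\Omega=\bigwedge_{i=1}^k\,(P_0\,dP_i-P_i\,dP_0).
\end{equation}
Where $P_0\ne0$, we have $\Omega=P_0^{2k}\,dF_1\wedge\dots\wedge dF_k$ with $F_i=P_i/P_0$. The case of smooth $F_i$ is $P_0=1$. We shall assume
\begin{equation}\label{defect}
\Omega\wedge\omega^{d+1}=0 .
\end{equation}
At a point where the $dF_i$ are defined and independent, (\ref{defect}) means that $\omega$ has rank at most $2d$ on their common kernel. Let $\A_D$ be the finite-dimensional space of functions spanned by the monomials of degree $D$ in $P_0,\dots,P_k$.

The following is Ziglin's Lemma \cite{Z}. We include the argument, since we need it for formal series and together with (\ref{defect}).

\begin{Lemma}\label{ziglin}
Assume (\ref{defect}), and let $z\notin\Flat(\Omega)$. Then no non-zero element of any $\A_D$ is flat at $z$. Moreover, there are $D$ and non-zero $G_1,\dots,G_k\in\A_D$ such that the rational functions $r_i=[G_i]_z/[P_0^D]_z$ on the tangent space at $z$ satisfy
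\begin{equation}\label{rs}
dr_1\wedge\dots\wedge dr_k\ne0,\qquad dr_1\wedge\dots\wedge dr_k\wedge\omega_z^{d+1}=0 .
\end{equation}
\end{Lemma}

\begin{proof}
Take Darboux coordinates centered at $z$, and let $\mathbb K$ be the field of fractions of the ring of formal power series in these coordinates. Order and initial form extend multiplicatively to $\mathbb K\setminus0$, and $[f]$ is a homogeneous rational function of degree $\ord f$. A partial derivative lowers the order by at most one. The order of a form with coefficients in $\mathbb K$ is the least order of a coefficient.

The function $P_0$ is not flat at $z$, since otherwise $\Omega$ would be. So the quotients $P_i/P_0$ define elements $f_i\in\mathbb K$, and $\Theta(f):=df_1\wedge\dots\wedge df_k\ne0$. Hence the $f_i$ are algebraically independent over $\R$, as one sees by differentiating a relation of least degree. This gives the first claim.

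For any tuple $f\in\mathbb K^k$ with $\Theta(f)\ne0$, put $w_i=\ord f_i$. Then
\begin{equation}\label{expansion}
\Theta(f)=d[f_1]\wedge\dots\wedge d[f_k]+\Bigl(\text{terms of order}>\sum(w_i-1)\Bigr),
\end{equation}
and the coefficients of the first summand are homogeneous of degree $\sum(w_i-1)$. Thus $\delta(f):=\ord\Theta(f)-\sum(w_i-1)$ is a non-negative integer. It is zero exactly when the first summand is non-zero.

Suppose $\delta(f)>0$. By the Jacobian criterion, the $[f_i]$ satisfy a non-trivial polynomial relation. Give the $i$-th variable the weight $w_i$. The weighted-homogeneous components of a relation are relations, so we may choose a non-zero weighted-homogeneous relation $R$ of least ordinary degree. Let $w$ be its weight, and choose $j$ with $\partial_jR\ne0$. By minimality $(\partial_jR)([f_1],\dots,[f_k])\ne0$. Therefore
$$
\ord\,(\partial_jR)(f)=w-w_j,\qquad \ord R(f)>w .
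$$
Replace $f_j$ by $R(f)$. This multiplies $\Theta(f)$ by the non-zero element $(\partial_jR)(f)$; in particular $R(f)\ne0$. The number $\delta$ changes by $(w-w_j)-(\ord R(f)-w_j)<0$.

After finitely many steps we reach a tuple with $\delta=0$. Its entries are polynomials in the original $f_i$, so they have the form $G_i/P_0^D$ with $G_i\in\A_D$ and a common $D$. Its form $\Theta$ is a multiple of the original one, so $\Theta\wedge\omega^{d+1}=0$. Since $\omega$ has constant coefficients, (\ref{expansion}) gives (\ref{rs}).
\end{proof}

\subsection{Linear symmetries of the initial forms}

Let $(T,\omega)$ be a symplectic vector space, and let $\Lambda\in\mathfrak{sp}(T)$ be diagonalizable over $\R$, with eigenspaces $E_\chi$. Then $\omega(E_\chi,E_{\chi'})=0$ unless $\chi+\chi'=0$. For $V\subset\R$ put $E_V=\bigoplus_{\chi\in V}E_\chi$. Let $X_\Lambda$ be the derivative along the vector field $u\mapsto\Lambda u$, and $\partial_v$ the derivative along a constant vector $v$. A rational function $r$ on $T$ is {\bf $\Lambda$-invariant} if $X_\Lambda r=0$. A polynomial $p$ has {\bf weight} $c$ if $X_\Lambda p=cp$.

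\begin{Lemma}\label{linear}
Let $r_1,\dots,r_k$ be rational functions on $T$ satisfying (\ref{rs}), and let $\Sigma\subset T$ be a subspace. Assume that the functions $r_i$ and $\partial_vr_i$, $v\in\Sigma$, are all $\Lambda$-invariant. Then $\Sigma\subset E_V$ for a $\Q$-linear subspace $V\subset\R$ with $\dim_\Q V\le d$.
\end{Lemma}

\begin{proof}
Let $U$ be the space of vectors $v$ with $\partial_vr_i=0$ for all $i$. The identity $\partial_vX_\Lambda-X_\Lambda\partial_v=\partial_{\Lambda v}$ gives $\Lambda U\subset U$ and $\Lambda\Sigma\subset U$. Hence, for $\chi\ne0$, the $E_\chi$-component of every vector of $\Sigma$ lies in $U$.

Let $V$ be the $\Q$-span of those $\chi$ for which $\Sigma$ has a non-zero projection to $E_\chi$. Then $\Sigma\subset E_V$. Suppose $\dim_\Q V>d$. Then there are rationally independent eigenvalues $\chi_0,\dots,\chi_d$ and non-zero vectors $e_a\in U\cap E_{\chi_a}$. On the $\Q$-span of all eigenvalues choose $\Q$-linear functionals $\sigma_a$ with $\sigma_a(\chi_b)=\delta_{ab}$. Let $\Lambda_a$ act on $E_\chi$ as multiplication by $\sigma_a(\chi)$. These operators commute. They belong to $\mathfrak{sp}(T)$, since $\sigma_a(-\chi)=-\sigma_a(\chi)$.

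Each $r_i$ is $\Lambda_a$-invariant. Indeed, write $r_i=p/q$ in lowest terms. Then $qX_\Lambda p=pX_\Lambda q$, so $p$ divides $X_\Lambda p$. As $X_\Lambda$ does not raise degrees, $p$ has some weight $c$, and then so does $q$. In coordinates diagonalizing $\Lambda$, the weight of a monomial is an integer combination of eigenvalues. Hence all monomials of $p$ and $q$ have weight $\sigma_a(c)$ with respect to $\Lambda_a$.

Thus at a generic point $u\in T$ the vectors $e_0,\dots,e_d,\Lambda_0u,\dots,\Lambda_du$ lie in the common kernel of the $d_ur_i$. By (\ref{rs}), the rank of $\omega$ on this kernel is at most $2d$. On the other hand, $\omega(\Lambda_au,\Lambda_bu)=-\omega(\Lambda_b\Lambda_au,u)$ is both symmetric and skew in $a,b$, so it is zero. Also
$$
\omega(e_b,\Lambda_au)=-\delta_{ab}\,\omega(e_b,u),
$$
and $\omega(e_b,u)\ne0$ for generic $u$. So the Gram matrix of our $2d+2$ vectors is non-degenerate, a contradiction.
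\end{proof}

\section{Submanifolds that carry the entropy}\label{S3}

\subsection{Submanifolds defined by minors}

The singular set of a smooth integrable system need not admit a stratification. The following lemma is our substitute for one.

\begin{Lemma}\label{strata}
Let $\A_1,\A_2,\dots$ be finite-dimensional spaces of smooth functions on a manifold. There is a countable family $\mathcal S$ of embedded submanifolds such that every point $z$ lies on some $S\in\mathcal S$ with the following property. If $v\in T_zS$ and $G\in\A_D$ is not flat at $z$, then $\partial_v[G]_z$ is either zero or the initial form at $z$ of an element of $\A_D$.
\end{Lemma}

\begin{proof}
Using a countable atlas, we may work in one chart. For $D,a\ge1$ consider the linear map
$$
J_{D,a}(y):\ G\longmapsto\bigl(\partial^\alpha G(y)\bigr)_{|\alpha|<a},\qquad G\in\A_D .
$$
In a fixed basis of $\A_D$ it is a matrix depending smoothly on the point $y$. Let $\mathcal M$ be the countable set of all minors of all these matrices. Let $\mathcal S$ consist of the chart itself and of all sets
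$$
\{m_1=\dots=m_l=0,\quad dm_1\wedge\dots\wedge dm_l\ne0\},\qquad m_1,\dots,m_l\in\mathcal M .
$$
Given $z$, choose minors vanishing at $z$ whose differentials form a basis of the span of $\{d_zm:\ m\in\mathcal M,\ m(z)=0\}$. Let $S\ni z$ be the submanifold they define, or the whole chart if the span is zero. Then every minor that vanishes at $z$ has zero derivative along every $v\in T_zS$.

Fix such a $v$ and write $J=J_{D,a}$. We claim that
\begin{equation}\label{det}
(\partial_vJ)(z)\bigl(\ker J(z)\bigr)\subset\operatorname{im}J(z).
\end{equation}
This is the usual description of the tangent space to the matrices of a given rank $\rho$. Constant changes of bases replace minors by linear combinations of minors of the same size, so we may assume $J(z)=\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. The minors of size $\rho+1$ bordering $I_\rho$ then have, as their derivatives along $v$, the entries of the lower right block of $(\partial_vJ)(z)$. So this block is zero, which is (\ref{det}).

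Now let $G\in\A_D$ have order $a$ at $z$. If $a=0$, then $\partial_v[G]_z=0$. Otherwise $G\in\ker J_{D,a}(z)$, and (\ref{det}) gives $G'\in\A_D$ with $\partial^\alpha G'(z)=\partial^\alpha\partial_vG(z)$ for all $|\alpha|<a$. Thus the Taylor polynomial of $G'$ of degree $a-1$ at $z$ equals $\partial_v[G]_z$.
\end{proof}

\subsection{Ruelle's inequality along submanifolds}

From here to the end of Section~\ref{S4}, $K\subset W$ is compact, $\ph$ is a symplectomorphism between neighborhoods of $K$ with $\ph(K)=K$, and $\mu$ is an ergodic $\ph$-invariant probability measure on $K$. Embed $W$ in some $\R^N$ and give it the induced Riemannian metric. For a linear map $A$ of Euclidean spaces with singular values $s_i$, put
$$
\mathcal J(A)=\prod_i\max(1,s_i)=\max_{l\ge0}\|{\textstyle\bigwedge^l}A\| .
$$
The next proof is Ruelle's counting argument \cite{R}, carried out on a large compact part of the submanifolds.

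\begin{Lemma}\label{ruelle}
Let $S_1,S_2,\dots$ be embedded submanifolds of $W$, and let $\beta\ge0$. Assume that $\mu$-almost every $z$ lies on some $S_j$ such that
$$
\limsup_{m\to+\infty}\frac1m\log\mathcal J(d_z\ph^m|_{T_zS_j})\le\beta .
$$
Then $h_\mu(\ph)\le\beta$.
\end{Lemma}

\begin{proof}
Choose $L\ge1$ with $\mathcal J(d_z\ph^m)\le L^m$ for all $z\in K$, $m\ge1$. Fix $\eps>0$. For every sufficiently large $m$, the union of the Borel sets
$$
Y_j=\{z\in K\cap S_j:\ \mathcal J(d_z\ph^m|_{T_zS_j})<e^{m(\beta+\eps)}\}
$$
has measure greater than $1-\eps$. Fix such an $m$. By regularity of $\mu$, there are finitely many pairwise disjoint compact sets $Z_j\subset Y_j$ whose union $Z$ has measure greater than $1-\eps$.

Let $\mathcal C_\tau$ be the partition of $K$ by a grid of half-open cubes of side $\tau$. For small $\tau$, a cube meets at most one $Z_j$. For $y,z\in Z_j$ let $w$ be the orthogonal projection of $y-z$ to $T_zS_j$. Since $Z_j$ is a compact subset of an embedded submanifold,
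$$
\ph^m(y)=\ph^m(z)+d_z\ph^m(w)+o(|y-z|)
$$
uniformly in $y,z\in Z_j$. So, for small $\tau$, if a cube $C$ contains $z\in Z_j$, then $\ph^m(C\cap Z)$ lies in the $\tau$-neighborhood of the ellipsoid $\ph^m(z)+d_z\ph^m(B)$. Here $B\subset T_zS_j$ is the ball of radius $\sqrt N\tau$. By comparison of volumes, this neighborhood meets at most $c\,\mathcal J(d_z\ph^m|_{T_zS_j})\le c\,e^{m(\beta+\eps)}$ cubes, where $c$ depends only on $N$. The same argument with $K\subset W$ in place of $Z_j\subset S_j$ shows that $\ph^m(C\cap K)$ meets at most $cL^m$ cubes.

With $\mathcal Z=\{Z,K\setminus Z\}$, the elementary properties of conditional entropy give
\begin{align*}
h_\mu(\ph^m,\mathcal C_\tau)&\le H_\mu(\ph^{-m}\mathcal C_\tau\mid\mathcal C_\tau)
\le H_\mu(\mathcal Z)+H_\mu(\ph^{-m}\mathcal C_\tau\mid\mathcal C_\tau\vee\mathcal Z)\\
&\le\log(2c)+m(\beta+\eps)+\eps m\log L .
\end{align*}
As $\tau\to0$, the left side tends to $h_\mu(\ph^m)=m\,h_\mu(\ph)$, see \cite[Theorem 8.3]{Wa}. Divide by $m$, let $m\to\infty$, and then let $\eps\to0$.
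\end{proof}

\subsection{The basic inequality}

We use the Oseledets theorem in the following form (see \cite{BP}). On an invariant Borel set of full measure there is an invariant Borel splitting $T_zW=\bigoplus_\chi E_\chi(z)$ such that
$$
\lim_{m\to\pm\infty}\frac1m\log|d_z\ph^m(u)|=\chi
$$
uniformly over unit vectors $u\in E_\chi(z)$. The exponents $\chi$ and the dimensions of the $E_\chi$ do not depend on $z$. We call the points of this set {\bf Oseledets points}.

Let $\Lambda_z$ be the operator acting on $E_\chi(z)$ as multiplication by $\chi$. For $u\in E_\chi$, $u'\in E_{\chi'}$, invariance of $\omega$ gives $|\omega(u,u')|\le e^{m(\chi+\chi')+o(|m|)}$ as $m\to\pm\infty$. So $\omega(u,u')=0$ unless $\chi+\chi'=0$, which means that $\Lambda_z\in\mathfrak{sp}(T_zW)$.

Let $\widehat W\to W$ be a covering, possibly the identity. We lift $\omega$ and the metric to it, and identify the tangent space at a point $\hat z$ over $z$ with $T_zW$. Let $P_0,\dots,P_k$ be smooth functions on $\widehat W$. For a point $\hat z\notin\Flat(\Omega)$ over an Oseledets point $z$, consider the condition
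\begin{itemize}
\item[\bf(I)] For all $D$ and all non-zero $G\in\A_D$, the function $[G]_{\hat z}/[P_0^D]_{\hat z}$ is $\Lambda_z$-invariant.
\end{itemize}

\begin{theorem}\label{basic}
Assume (\ref{defect}), and assume that $\mu$-almost every $z$ has a preimage $\hat z\notin\Flat(\Omega)$ satisfying {\bf(I)}. Then
$$
h_\mu(\ph)\le\beta_d:=\max_V\sum_{\chi\in V,\ \chi>0}\chi\dim E_\chi,
$$
where $V$ runs over the $\Q$-linear subspaces of $\R$ of dimension at most $d$. In particular, $h_\mu(\ph)=0$ if $d=0$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{strata} to the spaces $\A_D$ on $\widehat W$, using charts that project injectively to $W$. Then $\mathcal S$ projects to a countable family of embedded submanifolds of $W$.

Let $\hat z$ be as in the statement. Take $S\ni\hat z$ from Lemma~\ref{strata} and $r_i=[G_i]/[P_0^D]$ from Lemma~\ref{ziglin}, all initial forms being at $\hat z$. For $v\in T_{\hat z}S$,
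$$
\partial_vr_i=\frac{\partial_v[G_i]}{[P_0^D]}-r_i\,\frac{\partial_v[P_0^D]}{[P_0^D]} .
$$
Each numerator is zero or the initial form of an element of $\A_D$. By {\bf(I)}, both $r_i$ and $\partial_vr_i$ are $\Lambda_z$-invariant. Lemma~\ref{linear} gives $T_{\hat z}S\subset E_V(z)$ for some $V$ with $\dim_\Q V\le d$.

Choose a basis of $E_V(z)$ consisting of vectors from the spaces $E_\chi(z)$. Evaluating the exterior powers of $d_z\ph^m$ on wedge products of these vectors, we get $\mathcal J(d_z\ph^m|_{E_V(z)})\le e^{m\beta_d+o(m)}$. Restriction to a subspace does not increase $\mathcal J$, so Lemma~\ref{ruelle} applies with $\beta=\beta_d$.
\end{proof}

\section{Initial forms of integrals}\label{S4}

We now verify {\bf(I)}, first for smooth integrals and then for quotients.

\subsection{Smooth integrals}

\begin{Lemma}\label{smooth}
Let $\hat\ph$ be a lift of $\ph$ to $\widehat W$, and let $\hat z$ lie over an Oseledets point $z$. Let $G$ be a smooth $\hat\ph$-invariant function, not flat at $\hat z$. If the norm of $[G]_{\hat\ph^m(\hat z)}$ is at most $e^{o(|m|)}$ as $m\to\pm\infty$, then $[G]_{\hat z}$ is $\Lambda_z$-invariant.
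\end{Lemma}

\begin{proof}
The order $a$ of $G$ is constant along the orbit. Let $b_m$ be the symmetric $a$-linear form corresponding to $[G]_{\hat\ph^m(\hat z)}$. For any exponents $\chi^1,\dots,\chi^a$ and vectors $u_i\in E_{\chi^i}(z)$,
$$
|b_0(u_1,\dots,u_a)|=|b_m(d_z\ph^mu_1,\dots,d_z\ph^mu_a)|\le e^{m(\chi^1+\dots+\chi^a)+o(|m|)} .
$$
Letting $m$ tend to $+\infty$ or $-\infty$, we see that the left side is zero unless $\sum\chi^i=0$. So $[G]_{\hat z}$ has weight zero.
\end{proof}

\subsection{Integrals with poles}

The numerator and the denominator of an integral need not be integrals, and their initial forms need not have weight zero. Here we use recurrence instead.

\begin{Lemma}\label{quotient}
Let $\widehat W=W$ and $K\cap\Flat(\Omega)=\emptyset$. Assume that near $K$
\begin{equation}\label{inv}
(P_i\circ\ph)\,P_0=P_i\,(P_0\circ\ph),\qquad i=1,\dots,k .
\end{equation}
Then {\bf(I)} holds at $\mu$-almost every point.
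\end{Lemma}

\begin{proof}
Fix $D$, and at first fix also a non-zero $G\in\A_D$. Put $p_z=[G]_z$ and $q_z=[P_0^D]_z$. These are non-zero polynomials that depend on $z\in K$ in a Borel way. By (\ref{inv}), $(G\circ\ph)P_0^D=G\,(P_0^D\circ\ph)$. Taking initial forms and iterating, we obtain
\begin{equation}\label{equiv}
\frac{p_z}{q_z}=\frac{p_{\ph^m(z)}\circ d_z\ph^m}{q_{\ph^m(z)}\circ d_z\ph^m}.
\end{equation}

Choose Borel orthonormal bases in the spaces $E_\chi(z)$. In these bases $\Lambda_z$ is a constant diagonal matrix $\Lambda$, and $d_z\ph^m=e^{m\Lambda}B_m$, where $B_m$ commutes with $\Lambda$ and $\|B_m^{\pm1}\|=e^{o(m)}$. Every polynomial is a sum of components of distinct weights. We measure a polynomial by the largest absolute value of its coefficients. Let $Y_l$ be the set of Oseledets points $z$ such that $p_z,q_z$ have degree at most $l$ and all their non-zero components have norm in $[1/l,l]$. These sets cover almost all of $K$. By Poincar\'e recurrence, for almost every $z$ there are $l$ and $m_j\to+\infty$ with $z_j=\ph^{m_j}(z)\in Y_l$.

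Only finitely many weights occur in degree at most $l$. Passing to a subsequence, we may assume that the highest weight $a$ in $p_{z_j}$ and the highest weight $b$ in $q_{z_j}$ do not depend on $j$. Let $p^j$ and $q^j$ be the numerator and the denominator on the right of (\ref{equiv}) for $m=m_j$. Composition with $e^{m\Lambda}B_m$ preserves weights, and it multiplies the norm of a component of weight $c$ and degree at most $l$ by $e^{cm+o(m)}$. Hence
$$
\|p^j\|=e^{am_j+o(m_j)},\qquad\|q^j\|=e^{bm_j+o(m_j)} .
$$
Along a further subsequence, $p^j/\|p^j\|$ and $q^j/\|q^j\|$ converge to non-zero polynomials $p^\infty$ and $q^\infty$, of weights $a$ and $b$ respectively. Since $p_zq^j=q_zp^j$, the ratio $\|p^j\|/\|q^j\|$ converges to the finite positive number $\kappa=\|p_zq^\infty\|/\|q_zp^\infty\|$. Therefore $a=b$, and $p_z/q_z=\kappa\,p^\infty/q^\infty$ is $\Lambda$-invariant.

It remains to make the exceptional null set independent of $G$. For each integer $\nu$ consider the subspace
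$$
\A_D^\nu(z)=\{G\in\A_D:\ \ord_zG-\ord_zP_0^D\ge\nu\} .
$$
It is the kernel of a jet map, so it is a Borel function of $z$ with values in the Grassmannians of $\A_D$. By (\ref{equiv}) it is $\ph$-invariant, and by ergodicity it is constant almost everywhere. (Ergodicity is used similarly in \cite{LLZ}.) Choose a basis of $\A_D$ such that each of these nested constant subspaces is spanned by a part of the basis. Then, at almost every $z$, the initial form of any non-zero $G\in\A_D$ is a linear combination of the initial forms of the basis elements. So it suffices to apply the first part of the proof to the basis elements, for each of the countably many $D$.
\end{proof}

\section{Proofs of the main theorems}\label{S5}

We use the variational principle \cite[\S8.2]{Wa}: the topological entropy of a homeomorphism of a compact metric space is the supremum of the entropies of its ergodic probability measures.

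\subsection{Proof of Theorem~\ref{th2}}

Take $\widehat W=W$, $P_0=1$, $P_i=F_i$ and $d=0$. Since $\ph^*\Omega=\Omega$, the compact set $K\cap\Flat(\Omega)$ is invariant, and an ergodic measure $\mu$ gives it measure $0$ or $1$. Suppose the measure is $0$. All elements of $\A_D$ are $\ph$-invariant, and their derivatives of each order are bounded on $K$. By Lemma~\ref{smooth}, condition {\bf(I)} holds almost everywhere, so $h_\mu(\ph)=0$ by Theorem~\ref{basic}. Thus every ergodic measure of positive entropy is carried by $K\cap\Flat(\Omega)$, and the variational principle finishes the proof. \hfill$\square$

\subsection{Absence of flat points}

In this subsection $M$ is a complete connected Riemannian manifold, not necessarily compact, and $\ph_t$ is its geodesic flow on $T^*M\setminus0$. The functions analytic in momenta form an algebra that is closed under partial derivatives in canonical coordinates. Since $n\ge2$, the fibers $T_x^*M\setminus0$ are connected. Hence a function analytic in momenta that vanishes identically on no fiber is nowhere flat.

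First we check that an integral cannot jump when a trajectory crosses the zero set of its denominator.

\begin{Lemma}\label{nojump}
If $P/Q$ is an integral meromorphic in momenta, then $(P\circ\ph_t)\,Q=P\,(Q\circ\ph_t)$ everywhere, for all $t$.
\end{Lemma}

\begin{proof}
Call a point $b$ bad if $t\mapsto Q(\ph_t(b))$ is flat at $t=0$. Cover $T^*M\setminus0$ by countably many flow boxes, with coordinates $(t,y)$ in which the flow is generated by $\partial_t$. At a bad point $b$ choose a non-zero derivative $\partial_t^j\partial_y^\alpha Q(b)$ with $|\alpha|$ as small as possible. Then $\alpha\ne0$. Omitting one $y$-differentiation, we get a derivative $f$ of $Q$ with $f(b)=\partial_tf(b)=0$ and $d_bf\ne0$. So $b$ is a critical point of the projection $(t,y)\mapsto y$ restricted to the hypersurface $\{f=0,\ df\ne0\}$. There are countably many such hypersurfaces. By Sard's theorem, the trajectories containing a bad point fill a set of measure zero.

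On any other trajectory the zeros of $Q$ are isolated and of finite order. On each interval between them, $P=cQ$ with a constant $c$. Comparing Taylor series at a zero shows that the constants on its two sides agree. So the identity holds almost everywhere, and by continuity everywhere.
\end{proof}

\begin{Lemma}\label{spread}
Let $\Theta$ be a differential form on $T^*M\setminus0$ whose coefficients are analytic in momenta. Assume that $Q\,\ph_t^*\Theta=(Q\circ\ph_t)\,\Theta$ for all $t$, where $Q$ is a smooth nowhere flat function. If $\Theta$ is flat at one point, then $\Theta\equiv0$.
\end{Lemma}

\begin{proof}
Multiplication by a nowhere flat function does not change the set of flat points. So $\Flat(\Theta)$ is invariant under the flow.

Let $\Theta$ be flat at $(x,p)$, and let $\theta$ be one of its coefficients. Each function $\partial_x^\alpha\theta(x,\cdot)$ is analytic on the connected fiber and flat at $p$, hence identically zero. So $\Flat(\Theta)$ contains the whole fiber over $x$.

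Every other point $x'$ is joined to $x$ by a geodesic. Therefore $\Flat(\Theta)$ meets the fiber over $x'$, and then it contains this fiber too.
\end{proof}

\subsection{Proof of Theorems~\ref{th1}, \ref{th3} and \ref{th4}}

By the variational principle it suffices to prove Theorem~\ref{th4}. Let $W=T^*M\setminus0$, let $K$ be the unit cotangent bundle, and let $\ph=\ph_1$. The differential of the Hamiltonian is invariant and non-zero along $K$, so the Lyapunov exponent normal to $K$ is zero. Thus the positive exponents of $\mu$ in $W$ are $\chi_1,\dots,\chi_s$, and we only have to check the assumptions of Theorem~\ref{basic}.

\medskip
{\bf Case 1: integrals on $T^*M$, meromorphic in momenta.}
Write $F_i=P_i/P_0$, where $P_0$ is the product of the denominators, and define $\Omega$ by (\ref{Omega}). The function $P_0$ is nowhere flat. By Lemma~\ref{nojump}, (\ref{inv}) holds for every $\ph_t$. Hence
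$$
P_0^{2k}\,\ph_t^*\Omega=(P_0^{2k}\circ\ph_t)\,\Omega
$$
on the dense open set where $P_0$ and $P_0\circ\ph_t$ are non-zero, and so everywhere. The form $\Omega\wedge\omega^{d+1}$ satisfies the same equation, and Lemma~\ref{spread} applies to both forms.

By assumption, there is a non-empty open set on which $\Omega\ne0$ and $\Omega\wedge\omega^{d+1}=0$. Therefore $\Flat(\Omega)$ is empty and (\ref{defect}) holds everywhere. Lemma~\ref{quotient} gives {\bf(I)} almost everywhere.

\medskip
{\bf Case 2: polynomial integrals on $T^*\widetilde M$ of subexponential growth.}
Take $\widehat W=T^*\widetilde M\setminus0$, $P_0=1$ and $P_i=F_i$. Let $\hat\ph$ be the time-one map of the geodesic flow of $\widetilde M$. As in Case 1, Lemma~\ref{spread} shows that $\Flat(\Omega)$ is empty and that (\ref{defect}) holds everywhere. Every $G\in\A_D$ is a polynomial integral of subexponential growth. To apply Lemma~\ref{smooth}, we must bound its derivatives.

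On a connected Riemannian manifold, the polynomial integrals of degree at most $l$ form a finite-dimensional space (see \cite{Wo,KM2}). Denote this space for $\widetilde M$ by $\mathcal K_l$; the deck group acts on it. Let $B\subset\widetilde M$ be a closed ball whose translates cover $\widetilde M$. By Lemma~\ref{spread}, applied to functions, $G\mapsto\max_{x\in B}\|G\|_x$ is a norm on $\mathcal K_l$. So it dominates every seminorm on $\mathcal K_l$ up to a constant. Applying this to the pullbacks of $G$ by deck transformations $\gamma$, we get
$$
|\nabla^aG(\hat y)|\le C_{a,l}\,\max_{x\in\gamma B}\|G\|_x\qquad\text{for all unit covectors $\hat y$ over $\gamma B$}.
$$
Here $\nabla$ refers to the lifted metric on $\widehat W$, and $C_{a,l}$ does not depend on $\gamma$.

For a unit covector $\hat z$, the point $\hat\ph^m(\hat z)$ lies over a translate $\gamma B$ contained in the ball of radius $|m|+\mathrm{const}$ about $x_0$. Hence $|\nabla^aG(\hat\ph^m(\hat z))|\le e^{o(|m|)}$ for every $a$. By Lemma~\ref{smooth}, {\bf(I)} holds over every Oseledets point.

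\medskip
In both cases Theorem~\ref{basic} gives (\ref{ineq}). \hfill$\square$

\begin{Rem}
Case 1 uses only that the flow is a complete Hamiltonian flow on $T^*M\setminus0$ without equilibria, that $K$ is a compact energy level, and that any two points of $M$ are joined by a geodesic. So Theorem~\ref{th1} also holds for smooth Finsler metrics.
\end{Rem}

\subsection{Proof of Corollary~\ref{cor2}}

Identify $TM$ with $T^*M$ by means of $g$, and put $L=(\det\bar g/\det g)^{1/(n+1)}\,\bar g^{-1}g$. By the theorem of Matveev and Topalov \cite{MT} (see also \cite[Theorem 2]{KM1}), the functions
$$
I_t(\xi)=g\bigl(\operatorname{adj}(L-t\,\mathrm{Id})\,\xi,\xi\bigr),\qquad t\in\R,
$$
are commuting integrals of the geodesic flow of $g$. Here $\operatorname{adj}$ is the adjugate.

At the given point, $L$ has $k$ distinct eigenvalues $\lambda_1,\dots,\lambda_k$. Let $\xi_j$ be the components of $\xi$ in the eigenspaces. Then $I_t(\xi)=\sum_j\Pi_j(t)|\xi_j|^2$, where $\Pi_j(t)=\det(L-t\,\mathrm{Id})/(\lambda_j-t)$. The polynomials $\Pi_j$ are linearly independent, so we can choose $t_1,\dots,t_k$ with $\det(\Pi_j(t_i))\ne0$. The differentials of $I_{t_1},\dots,I_{t_k}$ are then independent near any $\xi$ with all $\xi_j\ne0$. These integrals have defect $n-k$ there, and Theorem~\ref{th4} applies. \hfill$\square$

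\section{Sharpness of the assumptions: examples}\label{S6}

{\bf Flat points.} The Bolsinov--Taimanov flow \cite{BT} is Liouville integrable by smooth integrals and has positive entropy. So the right side in Theorem~\ref{th2} can be positive, and Theorem~\ref{th1} fails for integrals that are only smooth in momenta.

\medskip\noindent
{\bf Growth on the universal cover.} The metric $e^{2z}dx^2+e^{-2z}dy^2+dz^2$ on $\R^3$ has the complete family $H,p_x,p_y$, where $H$ is the Hamiltonian. These integrals grow at most exponentially. The compact quotients have fundamental groups of exponential growth, and hence positive entropy. So exponential growth cannot be allowed in Theorem~\ref{th3}.

The Heisenberg metric $dx^2+dy^2+(dz-x\,dy)^2$ has the complete family $H,p_y,p_z$, which grows at most linearly. Theorem~\ref{th3} gives zero entropy on its compact quotients, in agreement with Butler's results \cite{Bu}. Their fundamental groups are not virtually abelian, so by Taimanov's theorem \cite{T} their geodesic flows are not analytically Liouville integrable. Thus Theorem~\ref{th3} goes beyond \cite{CJ,LLZ} for analytic metrics as well.

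\medskip\noindent
{\bf Equality in Theorem~\ref{th4}.} Let $M$ be the product of a closed negatively curved manifold $M_0^{d+1}$, $d\ge1$, and a flat torus. The Hamiltonian and the momenta of the torus have defect $d$. The Liouville measure of $M_0\times\{\mathrm{pt}\}$ has exactly $d$ positive exponents, and by Pesin's formula \cite{BP} its entropy is their sum. So (\ref{ineq}) is an equality. The case $d=1$ shows that $n-1$ commuting polynomial integrals are not enough for Theorem~\ref{th1}.

\medskip\noindent
{\bf Resonances.} In general, the right side of (\ref{ineq}) cannot be replaced by $\chi_1+\dots+\chi_d$. Let $A\in SL(2,\mathbb Z)$ have eigenvalues $\lambda^{\pm1}$, $\lambda>1$. In eigencoordinates, the mapping torus of $A\times A:T^4\to T^4$ carries the metric
$$
dz^2+\lambda^{2z}(dx_1^2+dx_2^2)+\lambda^{-2z}(dy_1^2+dy_2^2).
$$
The integrals $H$, $p_{x_1}p_{y_1}$, $p_{x_1}p_{y_2}$, $p_{x_2}p_{y_1}$ commute and are independent on an open set, so $d=1$. On the set where $p_z=1$ and the other momenta vanish, the flow is the suspension of $(A\times A)^{\pm1}$. The Haar measure of a fiber $T^4$ is ergodic for the time-one map and has entropy $2\log\lambda$, while all its positive exponents equal $\log\lambda$.

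\end{document}
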